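\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Acal}{\mathscr{A}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Gcal}{\mathscr{G}}
\newcommand{\Hcal}{\mathscr{H}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Vcal}{\mathscr{V}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Picard's theorem for algebroid curves omitting general hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $d$-valued entire curve in $\Pro^n$ which omits $2n+2d-1$ general hyperplanes is constant. This number is optimal for every $n$ and $d$. It replaces the bound $2dn+1$, which is optimal when the hyperplanes are only required to be in general position. The result follows from a criterion, valid in any smooth projective variety, involving the multiplicative rank of the equations of the omitted divisors along algebraic curves. The criterion also shows that $n+2d$ general hypersurfaces of the same degree $k\ge n$ suffice, and it gives hyperbolic embeddings of the corresponding symmetric powers.
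\end{abstract}

\maketitle

\section{Introduction}

\subsection{Picard's theorem for many-valued maps}
In this article we determine how many general hyperplanes can be omitted by a non-constant $d$-valued holomorphic map from $\C$ to $\Pro^n$. The answer is classical in two cases. For $n=1$ it is $2d$, by R\'emoundos's extension of Picard's theorem \cite{Remoundos}. For $d=1$ it is $2n$, as a consequence of Borel's lemma; see \cite{Green}.

For arbitrary $n$ and $d$, the value distribution of these maps was studied by Stoll \cite{Stoll} and Ru \cite{Ru}. Ru's theorem implies that at most $2dn$ hyperplanes in general position can be omitted. This bound is attained by choosing $2d$ points on a line and $n$ hyperplanes through each of them. However, for $n,d\ge 2$ such arrangements are special. We will show that on a dense Zariski open set of arrangements the answer is
$$
2n+2d-2.
$$
We do not know of an earlier bound for general hyperplanes, valid for all $n$ and $d$, without a term proportional to $dn$. For recent progress on single-valued entire curves, we refer to the work of Guo, Hou, and Xie on complements of almost every hypersurface \cite{GHX1} and on surfaces of log general type \cite{GHX2}.

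\subsection{Some notation}
Varieties and curves are irreducible and defined over $\C$. A property holds for a \emph{general} parameter if it holds on a dense Zariski open set.

An \emph{algebroid map of degree $d$} to a variety $Y$ consists of a connected Riemann surface $B$, a proper holomorphic map $\pi\colon B\to\C$ of degree $d$, and a holomorphic map $g\colon B\to Y$. We denote it by $(B,g,\pi)$, or just by $g$, and we write $\deg g=d$.

The $d$-th symmetric power of $Y$ is denoted by $Y^{(d)}$. Entire curves in $Y^{(d)}$ decompose into algebroid maps of degree at most $d$. As in the work of Garcia-Fritz and Pasten \cite{GFP}, we use this to study hyperbolicity of $Y^{(d)}$ by working on $Y$. For Kobayashi hyperbolicity and hyperbolic embeddings we follow \cite{Kobayashi}.

\subsection{Connections with conjectures of Griffiths, Vojta, and Levin}\label{SecConj}
Ullrich \cite{Ullrich} bounded the ramification term of an algebroid function of degree $d$ by $2(d-1)$ times its characteristic. Combined with bounds of this kind, the second main theorem conjectured by Griffiths and Vojta (see \cite{Vojta}) predicts that an algebroid map of degree $d$ omitting $n+2d$ hyperplanes in general position is algebraically degenerate. Levin \cite[Section 5]{Levin} conjectured the same bound $n+2d$ for ample divisors in general position on any $n$-dimensional projective variety, in the parallel setting of integral points of degree $d$.

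The number $2n+2d-2$ has a similar explanation. Algebraic curves satisfy a logarithmic genus inequality with coefficient $q-2n$ relative to very general divisors of total degree $q$, by results of Chen \cite{Chen} and Pacienza--Rousseau \cite{PR}. An analogous inequality for algebroid maps, together with Ullrich's bound, would give $q-2n\le 2(d-1)$. We obtain this conclusion unconditionally, without proving such a second main theorem.

\subsection{Main results}
Let $X$ be a smooth projective variety of dimension $n\ge1$, let $\Acal$ be a very ample line sheaf on $X$, and let $s=(s_1,\dots,s_q)$ be non-zero global sections of $\Acal$. Let $D_j$ be the zero locus of $s_j$, and put
$$
U=X\smallsetminus(D_1\cup\dots\cup D_q).
$$
For a curve $C\subseteq X$ we let $J(C)=\{j: C\not\subseteq D_j\}$. Let $\rho(C)$ be the rank of the subgroup of $\C(C)^\times/\C^\times$ generated by the functions $s_i/s_j$ with $i,j\in J(C)$. We define
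$$
\rho(X,s)=\min_C\rho(C),
$$
where $C$ runs over all the curves in $X$, including those contained in some $D_j$.

\begin{theorem}[Picard criterion for algebroid maps]\label{ThmPicard}
Let $d\ge1$ be an integer. If $\rho(X,s)\ge 2d$, then every algebroid map to $U$ of degree at most $d$ is constant.
\end{theorem}

The same hypothesis gives a stronger conclusion, which yields many-valued versions of Montel's theorem and of the big Picard theorem.

\begin{theorem}[Hyperbolic embedding]\label{ThmEmb}
If $\rho(X,s)\ge 2d$, then $U^{(d)}$ is complete hyperbolic and hyperbolically embedded in $X^{(d)}$.
\end{theorem}

There is no genericity assumption in these two statements. To apply them we use the following estimate. We say that $\Acal$ \emph{separates $k+1$ points} if its global sections take arbitrary values at any $k+1$ distinct points of $X$. This always holds for $k=1$.

\begin{theorem}[The rank for general sections]\label{ThmRank}
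Let $k\ge 1$ and suppose that $\Acal$ separates $k+1$ points. For general $s\in H^0(X,\Acal)^q$ we have
$$
\rho(X,s)\ge q-n-\left\lfloor\frac{n-1}{k}\right\rfloor .
$$
\end{theorem}

Let us indicate where the number $2d$ comes from. If $g$ omits the divisors $D_j$, then the functions $\log|s_i/s_j|\circ g$ are harmonic on $B$. After passing to a suitable Brody limit, we control them by positive harmonic functions of linear growth on an open subset of $B$. A covering with $d$ sheets has room for only $2d$ independent functions of this kind. The resulting linear relations are turned into multiplicative relations on an algebraic curve by Ax's theorem.

A difficulty is that Hurwitz's theorem fails for individual branches. For $t\ne0$ the two-valued function given by $w^2-zw=t$ omits $0$, but its limit as $t\to0$ has the branch $w=z$. We will show that each sheet lost in a limit contributes at most one dimension to the span of the vectors of vanishing orders. Allowing limits to cross the divisor in a controlled way is in the spirit of the percolation method of Shiffman and Zaidenberg \cite{SZ}.

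\subsection{Applications}
Our first application answers the question raised at the beginning.

\begin{theorem}[The case of hyperplanes]\label{ThmHyperplanes}
Let $n,d\ge1$, and let $U$ be the complement of $q$ hyperplanes in $\Pro^n$.
\begin{itemize}
\item[(i)] If $q\ge 2n+2d-1$ and the hyperplanes are general, then every algebroid map to $U$ of degree at most $d$ is constant. Moreover, $U^{(d)}$ is complete hyperbolic and hyperbolically embedded in $(\Pro^n)^{(d)}$.
\item[(ii)] If $q\le 2n+2d-2$ and the hyperplanes are in general position, then there is a non-constant algebroid map to $U$ of degree at most $d$.
\end{itemize}
\end{theorem}

For more positive line sheaves we reach Levin's number $n+2d$, with constancy in place of algebraic degeneracy. The required positivity does not depend on $d$.

\begin{theorem}[The case of hypersurface sections]\label{ThmHypersurfaces}
Let $X\subseteq\Pro^N$ be a smooth projective variety of dimension $n\ge 1$, and let $U$ be the complement in $X$ of $q$ general hypersurfaces of degree $k\ge1$. If
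$$
q\ge n+2d+\left\lfloor\frac{n-1}{k}\right\rfloor,
$$
then the conclusions of Theorems \ref{ThmPicard} and \ref{ThmEmb} hold. In particular, $q\ge n+2d$ suffices when $k\ge n$.
\end{theorem}

We do not prove the conjectured algebraic degeneracy for $n+2d$ hyperplanes mentioned in Section \ref{SecConj}.

\section{Potential theory on finite coverings of the plane}

\subsection{Basic notation}\label{SecBasic}
We also consider triples $(B,g,\pi)$ over a disc, and we allow $B$ to be disconnected. Such a triple, with $g\colon B\to X$ and $\pi$ proper of degree $e$, is called a \emph{finite-valued map} of degree $e$. Its \emph{cycle map} is the holomorphic map to $X^{(e)}$ given by
$$
G(z)=\sum_{\pi(b)=z}g(b),
$$
where the points of a fibre are counted with multiplicity. Conversely, every holomorphic map $G\colon\C\to X^{(e)}$ arises in this way: one normalizes the curve $\{(z,x):x\in G(z)\}$ and repeats each component according to its multiplicity. The algebroid maps so obtained are the \emph{components} of $G$.

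We measure derivatives of cycle maps using a fixed projective embedding of $X^{(e)}$. Brody's lemma \cite{Brody} will be used in the following form. If $F_\nu$ are holomorphic maps from the unit disc to $X^{(e)}$ with $|F_\nu'(0)|\to\infty$, then there are non-constant holomorphic maps $\phi_\nu$ from discs exhausting $\C$ to the unit disc such that a subsequence of $F_\nu\circ\phi_\nu$ converges to an entire curve $F$ with $|F'|\le1=|F'(0)|$. Convergence always means locally uniform convergence.

Give $\Acal$ a Fubini--Study metric and scale the sections so that $\|s_j\|\le1$. The functions $\lambda_j=-\log\|s_j\|$ are continuous from $X$ to $[0,\infty]$. On a Riemann surface we regard $\Delta u$ and $|\nabla u|^2$ as measures, so that they do not depend on the choice of coordinate. If $s_j\circ g$ has isolated zeros, then
\begin{equation}\label{EqnPL}
\Delta(\lambda_j\circ g)=\mu_g-2\pi\sum_{b\in B}\ord_b(s_j\circ g)\,[b].
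\end{equation}
Here $[b]$ is the unit mass at $b$, and $\mu_g\ge0$ is a smooth measure independent of $j$.

Suppose that the cycle maps of finite-valued maps $(B_\nu,g_\nu,\pi_\nu)$ converge to an entire curve $G$. Then on each fixed disc the masses and the Green potentials of the measures $\pi_{\nu*}\mu_{g_\nu}$ are bounded uniformly for large $\nu$. Indeed, given $z_0$, choose a section $\sigma$ of $\Acal$ with no zero on $G(z_0)$. Near $z_0$ these measures are the Laplacians of the uniformly bounded functions
$$
z\longmapsto-\sum_{\pi_\nu(b)=z}\log\|\sigma(g_\nu(b))\|,
$$
and the assertion follows from Jensen's formula and compactness.

\subsection{The dimension bound}
In this subsection $B$ is connected and $\pi\colon B\to\C$ is proper of degree $e$. A continuous subharmonic function on $B$ which is bounded above is constant. In fact, its maximum on the fibres of $\pi$ is constant by Liouville's theorem, so the function attains its supremum. We refer to this as the \emph{parabolicity} of $B$.

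\begin{theorem}[Dimension bound]\label{ThmDim}
Let $E\subseteq\C$ be closed and non-empty, let $\delta(z)=\dist(z,E)$, and let $c>0$. Put $\Omega=\{\delta>2c\}$ and $\widetilde\Omega=\pi^{-1}(\Omega)$. Let $S\ge1$ be a superharmonic function on $\Omega$ which is bounded on $\{2c<\delta\le3c\}$. Let $\Hcal$ be the real vector space of harmonic functions $h$ on $B$ which are bounded outside $\widetilde\Omega$ and satisfy $h=O(S\circ\pi)$ on $\widetilde\Omega$. Then
$$
\dim(\Hcal/\R)\le 2e-1 .
$$
\end{theorem}

The proof follows an idea of Kjellberg \cite{Kjellberg}, who bounded the number of minimal positive harmonic functions in a plane domain in terms of their growth. We need the Denjoy--Carleman--Ahlfors theorem on $B$, and we include a proof by Carleman's method.

\begin{lemma}\label{LemmaDCA}
Let $v_1,\dots,v_N$ be non-constant, non-negative, continuous subharmonic functions on $B$. Suppose that $v_i=O(1+|\pi|)$ and that the sets $\{v_i>0\}$ are pairwise disjoint. Then $N\le2e$.
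\end{lemma}

\begin{proof}
Let $\Ecal_i(r)=\int_{|\pi|<r}|\nabla v_i|^2$. This is positive for large $r$, and it is $O(r^2)$ by the Caccioppoli inequality. For almost every $r$, the curve $\{|\pi|=r\}$ is a union of circles, each of angular length at least $2\pi$, and its total angular length is $2\pi e$. Let $\theta_i(r)$ be the angular length of the part where $v_i>0$. Thus $\sum_i\theta_i\le2\pi e$.

If $\theta_i<2\pi$, that part consists of arcs of length at most $\theta_i$, and $v_i$ vanishes at their ends. Since $v_i\Delta v_i\ge0$, Green's formula and Wirtinger's inequality give, for almost every such $r$,
$$
\Ecal_i(r)\le\int_{|\pi|=r}v_i\,r\partial_rv_i\,\dd\theta
\le\frac{\theta_i}{2\pi}\int_{|\pi|=r}\left((r\partial_rv_i)^2+(\partial_\theta v_i)^2\right)\dd\theta
=\frac{\theta_i}{2\pi}\,r\Ecal_i'(r).
$$
For large $r$ we deduce $r\Ecal_i'/\Ecal_i\ge2\pi/\theta_i\ge4-2\theta_i/\pi$. The inequality $r\Ecal_i'/\Ecal_i\ge4-2\theta_i/\pi$ is trivial when $\theta_i\ge2\pi$. Adding over $i$ and integrating, we obtain
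$$
r^{4N-4e}\ll\prod_i\Ecal_i(r)\ll r^{2N}.
$$
Hence $N\le2e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDim}]
Let $\Pcal$ be the cone of continuous functions $p\ge0$ on $B$ which vanish outside $\widetilde\Omega$, and which on $\widetilde\Omega$ are harmonic and $O(S\circ\pi)$. Put $\Vcal=\Pcal-\Pcal$, with the pointwise order. Its non-negative elements are exactly those of $\Pcal$.

\emph{Step 1: the elements of $\Pcal$ are $O(1+|\pi|)$.} We use a touching disc, as in \cite{Eremenko}. The sum $p_*$ of $p$ over the fibres of $\pi$ is harmonic and non-negative on $\Omega$, and it is bounded on $\{\delta\le3c\}$. Let $\delta(z)>3c$. The open disc with centre $z$ and radius $\delta(z)-2c$ is contained in $\Omega$. It contains a point $\zeta$ with $\delta(\zeta)=3c$ and $|\zeta-z|=\delta(z)-3c$. Harnack's inequality gives $p_*(z)\le 2\delta(z)p_*(\zeta)/c$, as required.

\emph{Step 2: harmonic majorants.} Let $v\ge0$ be continuous and subharmonic on $B$, zero outside $\widetilde\Omega$, and at most $KS\circ\pi$ on $\widetilde\Omega$ for some constant $K$. The open set $\widetilde\Omega_m=\widetilde\Omega\cap\{|\pi|<m\}$ is regular for the Dirichlet problem, since each of its boundary points lies on a non-degenerate continuum in the complement. Let $v_m$ be the solution on $\widetilde\Omega_m$ with boundary values $v$.

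By the maximum principle the $v_m$ increase with $m$ and $v\le v_m\le KS\circ\pi$. They converge to a harmonic function $\widehat v$ on $\widetilde\Omega$. Near a point of $\partial\widetilde\Omega$ the $v_m$ are uniformly bounded and vanish on $\partial\widetilde\Omega$, so a local barrier shows that $\widehat v$ tends to $0$ there. Extending by zero, we see that $\widehat v$ is the least element of $\Pcal$ above $v$.

Applying this to $\max(v,0)$ for $v\in\Vcal$ shows that $\Vcal$ is a vector lattice. We write $\wedge$ for its infimum, and we call $p,p'\in\Pcal$ \emph{disjoint} if $p\wedge p'=0$.

\emph{Step 3: $\dim\Vcal\le2e$.} Let $p_1,\dots,p_N\in\Pcal$ be non-zero and pairwise disjoint. Then $p_i$ is disjoint from $\sum_{l\ne i}p_l$, so it is not bounded above by this sum. Therefore the pointwise maxima
$$
v_i=\max\Bigl(p_i-\sum_{l\ne i}p_l,\ 0\Bigr)
$$
are non-zero. They vanish over $E$, and by Step 1 they satisfy the hypotheses of Lemma \ref{LemmaDCA}. Thus $N\le2e$.

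Take such a family with $N$ maximal. Every $p\in\Vcal$ with $0\le p\le p_i$ is a multiple of $p_i$. Otherwise $p-tp_i$ changes sign for some $0<t<1$, and replacing $p_i$ by the positive and negative parts of $p-tp_i$ in the lattice gives a larger disjoint family.

Now let $p\in\Pcal$, and let $t_i$ be maximal with $t_ip_i\le p$. The sum of disjoint elements is their supremum, so $p'=p-\sum_it_ip_i\ge0$. Each $p'\wedge p_i$ is a multiple of $p_i$, and it vanishes by the choice of $t_i$. The maximality of $N$ forces $p'=0$. Hence the $p_i$ span $\Vcal$.

\emph{Step 4: conclusion.} Let $h\in\Hcal$, with $|h|\le K$ outside $\widetilde\Omega$. Apply Step 2 to $v^\pm=\max(\pm h-K,0)$. We have $|h-v^++v^-|\le K$, hence $|h-v_m^++v_m^-|\le K$ on $\widetilde\Omega_m$. Thus $h$ is at bounded distance from the element $\widehat{v^+}-\widehat{v^-}$ of $\Vcal$.

A bounded element $v\in\Vcal$ is zero by parabolicity, because $|v|$ is subharmonic and vanishes over $E$. So we obtain a well-defined linear map $\Hcal\to\Vcal$. Its kernel consists of the constants. Its image contains no non-zero element of $\Pcal$, since a harmonic function on $B$ bounded below is constant. Therefore either $\Vcal=0$ or the image is a proper subspace. In both cases $\dim(\Hcal/\R)\le2e-1$.
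\end{proof}

\subsection{Vanishing orders of limits}
For a holomorphic map $g$ from a connected Riemann surface $B$ to $X$, let $J(g)=\{j:g(B)\not\subseteq D_j\}$. Let $V(g)\subseteq\R^{J(g)}$ be the span of the vectors
$$
\bigl(\ord_b(s_j\circ g)\bigr)_{j\in J(g)},\qquad b\in B .
$$
The following is our substitute for Hurwitz's theorem.

\begin{lemma}\label{LemmaLimit}
Let $J\subseteq\{1,\dots,q\}$ and let $V\subseteq\R^J$ be a subspace. Let $(B_\nu,g_\nu,\pi_\nu)$ be finite-valued maps of degree $e$ over discs exhausting $\C$, such that:
\begin{itemize}
\item $s_j\circ g_\nu$ vanishes identically for $j\notin J$ and has isolated zeros for $j\in J$;
\item $(\ord_b(s_j\circ g_\nu))_{j\in J}\in V$ for every $b\in B_\nu$.
\end{itemize}
Suppose that their cycle maps converge to $G\colon\C\to X^{(e)}$. Then every component $(B,g,\pi)$ of $G$ satisfies $J(g)\subseteq J$ and
$$
\deg g+\dim V(g)\le e+\dim V .
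$$
\end{lemma}

\begin{proof}
The inclusion is clear. From now on the index $j$ runs over $J(g)$, and we replace $V$ by its projection to $\R^{J(g)}$. We write $w_j=\lambda_j\circ g_\nu$ and $w=(w_j)_j$, omitting $\nu$ from the notation. Fix $0<\epsilon<1$ and $R>0$. The terms $O(1)$ below may depend on $\epsilon$ and $R$, but not on $\nu$, which is taken large.

Choose a compact interval $I\subseteq(R,\infty)$ of positive length such that over the annulus $\{|z|\in I\}$ the sections $s_j\circ g$ have no zeros, and the graph of $g$ does not meet the other irreducible components of the graph of $G$. This only requires us to avoid a discrete subset of $\C$.

\emph{Step 1: a circle with small oscillation.} Let $\eta>0$. There is a smooth compactly supported function $0\le\chi\le1$ on $\C$ which equals $1$ on $\{|z|\le\max I\}$ and satisfies $\int|\nabla\chi|^2\le\eta$. By Section \ref{SecBasic} we can choose $A\ge1$, independent of $\nu$, such that $\pi_{\nu*}\mu_{g_\nu}$ has mass at most $\eta A$ on the support of $\chi$.

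Let $u_j=\log(A+w_j)$. At a zero of $s_j\circ g_\nu$ this function has a $\log\log$ singularity, which has finite energy and carries no point mass. Hence \eqref{EqnPL} gives
$$
\Delta u_j=\frac{\mu_{g_\nu}}{A+w_j}-|\nabla u_j|^2 .
$$
We multiply by $(\chi\circ\pi_\nu)^2$, integrate by parts, and use the Cauchy--Schwarz inequality to get
$$
\int_{B_\nu}(\chi\circ\pi_\nu)^2|\nabla u_j|^2\le(2+4e)\eta .
$$
Take $\eta$ small in terms of $\epsilon,I,e,q$. By Fubini's theorem and Cauchy--Schwarz, there is $r_\nu\in I$ such that every $u_j$ has oscillation at most $\log(1+\epsilon)$ on each component $\Gamma$ of $\{|\pi_\nu|=r_\nu\}$. We can assume that this curve contains no critical point of $\pi_\nu$ and no zero of any $s_j\circ g_\nu$. Putting $t_{\Gamma,j}=\min_\Gamma(A+w_j)$, we have
\begin{equation}\label{EqnOsc}
t_{\Gamma,j}\le A+w_j\le(1+\epsilon)t_{\Gamma,j}\quad\text{on }\Gamma .
\end{equation}

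Over the annulus, the graph of $g_\nu$ splits into a part close to the graph of $g$, which has at least $\deg g$ sheets, and a part close to the remaining components. The vectors $t_\Gamma=(t_{\Gamma,j})_j$ are $O(1)$ when $\Gamma$ lies in the first part. There are at most $e-\deg g$ other circles $\Gamma$. Let $V_\nu$ be spanned by $V$ and by their vectors $t_\Gamma$. Then
$$
\dim V_\nu\le m:=\dim V+e-\deg g .
$$

\emph{Step 2: an estimate inside the circle.} On $\Sigma_\nu=\{|\pi_\nu|<r_\nu\}$, the Riesz decomposition and \eqref{EqnPL} give
$$
A+w_j=H_j+P_j-Q .
$$
Here $H_j$ is harmonic with boundary values $A+w_j$, the function $P_j\ge0$ is the Green potential of the zero divisor of $s_j\circ g_\nu$, and $Q\ge0$ is the Green potential of $\mu_{g_\nu}/2\pi$. Away from the zeros, the vector $(P_j)_j$ is a linear combination of vectors of vanishing orders, so it lies in $V$. The Green function of $\Sigma_\nu$ is at most the pull-back of that of the disc. Hence $Q=O(1)$ by Section \ref{SecBasic}.

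Let $\omega_\Gamma$ be the harmonic measure of $\Gamma$ in $\Sigma_\nu$, and let $T_j=\sum_\Gamma t_{\Gamma,j}\omega_\Gamma$. The vector $(T_j)_j$ is within $O(1)$ of $V_\nu$. By \eqref{EqnOsc} and the maximum principle,
$$
0\le H_j-T_j\le\epsilon H_j\le\epsilon w_j+O(1).
$$
Therefore, away from the zeros we have
\begin{equation}\label{EqnDist}
\dist(w,V_\nu)\le\epsilon|w|+O(1)\quad\text{on }\Sigma_\nu .
\end{equation}

\emph{Step 3: passage to the limit.} Along a subsequence, $V_\nu$ converges to a subspace $V'$ of dimension at most $m$. For $b\in B$ with $|\pi(b)|<R$ there are $b_\nu\in\Sigma_\nu$ with $g_\nu(b_\nu)\to g(b)$. Hence \eqref{EqnDist} holds for $(\lambda_j\circ g)_j$ and $V'$ on $\{|\pi|<R\}$, away from the zeros.

Let $\zeta$ be a local coordinate centred at such a point $b$, and let $v_b$ be the vector of vanishing orders at $b$. Then $(\lambda_j\circ g)_j=v_b\log|1/\zeta|+O(1)$. Letting $\zeta\to0$ we obtain
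$$
\dist(v_b,V')\le\epsilon|v_b| .
$$
If $m+1$ of the vectors $v_b$ were linearly independent, this would be impossible for $R$ large and $\epsilon$ small. Thus $\dim V(g)\le m$.
\end{proof}

\section{Proof of the main results}

\subsection{Multiplicative relations}
We use the following case of Theorem 3 in \cite{Ax}.

\begin{theorem}[Ax]\label{ThmAx}
Let $t\ge1$, and let $y_1,\dots,y_t$ be holomorphic functions on a disc which are $\mathbb{Q}$-linearly independent modulo constants. Then the field $\C(y_1,\dots,y_t,e^{y_1},\dots,e^{y_t})$ has transcendence degree at least $t+1$ over $\C$.
\end{theorem}

For a finite set $J$, let $\C^J_0$, $\R^J_0$, and $\Z^J_0$ denote the sets of vectors whose coordinates add up to $0$. For $a\in\C^J_0$, the form $\sum_{j\in J}a_j\,\dd\log s_j$ does not depend on the local trivialization of $\Acal$.

\begin{lemma}\label{LemmaCurve}
Let $g$ be a non-constant holomorphic map from a connected Riemann surface to $X$, and let $J=J(g)$. Suppose that $\sum_ja_j\,\dd\log(s_j\circ g)=0$ for all $a$ in a subspace of $\C^J_0$ of codimension at most $r$. Then there is a curve $C\subseteq X$ with $J(C)=J$ and $\rho(C)\le r$.
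\end{lemma}

\begin{proof}
Let $Y$ be the Zariski closure of the image of $g$, and let $Y^\circ=Y\smallsetminus\bigcup_{j\in J}D_j$. Among the quotients $s_i/s_j$ with $i,j\in J$, choose a maximal family $x_1,\dots,x_t$ which is multiplicatively independent modulo constants on $Y$. If $t=0$, the closure of any curve in $Y^\circ$ will do.

Let $t\ge1$, and let $\tau\ge1$ be the transcendence degree of $\C(x_1,\dots,x_t)\subseteq\C(Y)$. On a small disc choose logarithms $y_i$ of $x_i\circ g$. They are $\mathbb{Q}$-linearly independent modulo constants. By hypothesis their complex span modulo constants has dimension at most $r$. Theorem \ref{ThmAx} gives $t+1\le r+\tau$.

The non-empty fibres of $(x_1,\dots,x_{\tau-1})\colon Y^\circ\to(\C^\times)^{\tau-1}$ have positive dimension, since $\dim Y\ge\tau$. Let $C$ be the closure of a curve in one of them. Then $J(C)=J$ and $\rho(C)\le t-(\tau-1)\le r$.
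\end{proof}

\subsection{Hyperbolicity}
Fix $d\ge1$. An algebroid map $g$ to $X$ is called \emph{admissible} if it is non-constant and
$$
\deg g+\dim V(g)\le d .
$$

\begin{proposition}\label{PropMain}
If there is an admissible algebroid map, then $\rho(X,s)\le2d-1$.
\end{proposition}

\begin{proof}
\emph{Step 1: a minimal family.} Choose an admissible map $g_0$ with the least possible degree $e$, and among these choose one for which $J=J(g_0)$ has the least cardinality. Let $G_0$ be its cycle map. Let $\Gcal$ be the set of holomorphic maps $\C\to X^{(e)}$ which are limits of maps $G_0\circ\phi_\nu$, where the $\phi_\nu$ are non-constant holomorphic functions on discs exhausting $\C$. By a diagonal argument, $\Gcal$ also contains every limit of maps $G_\nu\circ\phi_\nu$ with $G_\nu\in\Gcal$.

The map $G_0\circ\phi_\nu$ is the cycle map of the normalized base change of $g_0$ by $\phi_\nu$. The vectors of vanishing orders of this base change are multiples of those of $g_0$. By Lemma \ref{LemmaLimit}, every non-constant component $g$ of a member of $\Gcal$ is admissible and satisfies $J(g)\subseteq J$. By the choice of $g_0$ we conclude:
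\begin{itemize}
\item[($*$)] Every non-constant $G\in\Gcal$ is the cycle map of an admissible algebroid map $g$ with $\deg g=e$ and $J(g)=J$.
\end{itemize}
Let $\Gcal_1=\{G\in\Gcal:|G'|\le1=|G'(0)|\}$. This set is non-empty by Brody's lemma, and it is compact by the Arzel\`a--Ascoli theorem.

\emph{Step 2: the distance to the boundary.} Use $\Acal$ to embed $X$ in $\Pro^N$. Multiplication of vectors defines a morphism from $X^{(e)}$ to the projective space of lines in $\mathrm{Sym}^e\C^{N+1}$. The product $s_j(x_1)\cdots s_j(x_e)$ is a linear form in $x_1\cdots x_e$. Fix a Hermitian norm on $\mathrm{Sym}^e\C^{N+1}$ and define
$$
W(x_1+\dots+x_e)=K_0+\sum_{j\in J}\log\frac{\|x_1\cdots x_e\|}{|s_j(x_1)\cdots s_j(x_e)|},
$$
where on the right we use representative vectors. Since $\|x_1\cdots x_e\|$ is comparable to $\|x_1\|\cdots\|x_e\|$, we can choose the constant $K_0$ so that
\begin{equation}\label{EqnW}
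W(x_1+\dots+x_e)\ge1+\sum_{i=1}^e\sum_{j\in J}\lambda_j(x_i).
\end{equation}
The function $W\colon X^{(e)}\to[1,\infty]$ is continuous. For $G\in\Gcal_1$, property ($*$) shows that $W\circ G$ is finite outside a discrete set, and the Poincar\'e--Lelong formula gives
\begin{equation}\label{EqnLapW}
\Delta(W\circ G)\le K_1|G'|^2\,\dd x\,\dd y
\end{equation}
for a constant $K_1$. By compactness of $\Gcal_1$ there is a constant $M$ such that
\begin{equation}\label{EqnM}
\min_{|z|\le1}W(G(z))<M\qquad\text{for every }G\in\Gcal_1 .
\end{equation}

From now on we fix $G\in\Gcal_1$, and we let $(B,g,\pi)$ be as in ($*$). The set $E=\{W\circ G\le M\}$ is closed and non-empty. Let $\delta(z)=\dist(z,E)$. Since $G$ is Lipschitz and $W$ is continuous, there is $c>0$ such that
\begin{equation}\label{EqnShell}
W\circ G\le M+1\quad\text{on }\{\delta\le3c\}.
\end{equation}

\emph{Step 3: a superharmonic majorant.} Let $\kappa|\dd z|$ be the Poincar\'e metric of curvature $-1$ on the components of $\Omega'=\{\delta>c\}$. We claim that $|G'|=O(\kappa)$ on $\Omega'$. Otherwise there are holomorphic maps $\psi_\nu$ from the unit disc to $\Omega'$ with $|(G\circ\psi_\nu)'(0)|\to\infty$. Brody's lemma then gives a member of $\Gcal_1$ along which $W\ge M$ everywhere, contrary to \eqref{EqnM}.

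Since $\Delta\log\kappa=\kappa^2\,\dd x\,\dd y$, the claim and \eqref{EqnLapW} show that
$$
S=W\circ G+K_2\log\frac{2}{c\kappa}
$$
is superharmonic on $\Omega'$ for a large enough constant $K_2>0$.

A point of $\Omega=\{\delta>2c\}$ is the centre of a disc of radius $c$ contained in $\Omega'$. Hence $\kappa\le2/c$ and $S\ge W\circ G$ on $\Omega$. On the other hand, $\Omega'$ is contained in the exterior of every disc of radius $c$ centred on $E$. Comparison with the Poincar\'e metric of this exterior gives $\kappa\ge1/(3c\log3)$ on $\{2c<\delta\le3c\}$. By \eqref{EqnShell}, $S$ is bounded there. Thus $E$, $c$, and $S$ satisfy the hypotheses of Theorem \ref{ThmDim}. Let $\Hcal$ be the resulting space of harmonic functions on $B$.

\emph{Step 4: linear relations.} Let $L\subseteq\R^J_0$ be the subspace of vectors orthogonal to $V(g)$. As $g$ is admissible, $L$ has codimension at most $d-e$. For $a\in L$ put
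$$
h_a=\sum_{j\in J}a_j\,\lambda_j\circ g .
$$
Both terms on the right of \eqref{EqnPL} cancel in this sum, so $h_a$ extends to a harmonic function on $B$. By \eqref{EqnW} we have $h_a=O(W\circ G\circ\pi)$. It follows from \eqref{EqnShell} and Step 3 that $h_a\in\Hcal$.

By Theorem \ref{ThmDim}, the vectors $a\in L$ for which $h_a$ is constant form a subspace of $\R^J_0$ of codimension at most
$$
(d-e)+(2e-1)\le2d-1 .
$$
For such an $a$, applying $\partial$ to $h_a$ gives $\sum_ja_j\,\dd\log(s_j\circ g)=0$. The same identity holds on the complex span of these vectors. Lemma \ref{LemmaCurve} now gives a curve $C$ with $\rho(C)\le2d-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPicard}]
A non-constant algebroid map $g$ to $U$ of degree at most $d$ has $V(g)=0$, so it is admissible. This is excluded by Proposition \ref{PropMain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEmb}]
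Suppose that $U^{(d)}$ is not hyperbolically embedded in $X^{(d)}$. Then there are holomorphic maps to $U^{(d)}$ from discs exhausting $\C$ which converge to a non-constant entire curve $G$ in $X^{(d)}$; see \cite[Section 3.6]{Kobayashi}. Apply Lemma \ref{LemmaLimit} with $e=d$, $J=\{1,\dots,q\}$, and $V=0$. It shows that a non-constant component of $G$ is admissible, contrary to Proposition \ref{PropMain}.

The complement of $U^{(d)}$ in $X^{(d)}$ is the support of the Cartier divisor $\prod_{i,j}s_j(x_i)=0$. A hyperbolically embedded complement of an effective Cartier divisor in a compact complex space is complete hyperbolic, by \cite[Section 3.3]{Kobayashi}.
\end{proof}

\subsection{General sections}
A dimension count proves Theorem \ref{ThmRank} outside a countable union of proper subvarieties. To pass to a Zariski open set we use Ax's theorem again, much as in the theory of anomalous subvarieties \cite{BMZ}.

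\begin{proof}[Proof of Theorem \ref{ThmRank}]
Put $r=q-n-\lfloor(n-1)/k\rfloor-1$. We may assume $r\ge0$, so that $q>n$. Let $Z$ be the set of tuples $s$ with $\rho(X,s)\le r$. We must show that $Z$ is not Zariski dense.

Fix $J\subseteq\{1,\dots,q\}$, let $i=q-\#J$, and fix a subgroup $\Lambda\subseteq\Z^J_0$ of rank $\ell$. Write $s^a=\prod_{j\in J}s_j^{a_j}$. Consider the tuples $(s,x_0,\dots,x_k)$, with distinct points $x_0,\dots,x_k\in X$, such that:
\begin{itemize}
\item for $j\notin J$ the section $s_j$ vanishes at all these points, and for $j\in J$ it vanishes at none;
\item $s^a(x_0)=\dots=s^a(x_k)$ for all $a\in\Lambda$.
\end{itemize}
Since $\Acal$ separates $k+1$ points, for fixed $x_0,\dots,x_k$ these conditions on $s$ have codimension $(k+1)i+k\ell$. Hence, for general $s$, the set of corresponding tuples $(x_0,\dots,x_k)$ is empty or has dimension at most $(k+1)(n-i)-k\ell$.

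There are countably many pairs $(J,\Lambda)$. Take $s$ for which this bound holds for all of them, and let $C\subseteq X$ be a curve. Let $J=J(C)$, and let $\Lambda$ consist of those $a$ for which $s^a$ is constant on $C$. The general point of $C^{k+1}$ satisfies the two conditions, so
$$
k\ell\le(k+1)(n-i-1).
$$
In particular $i\le n-1$, so $J$ is non-empty. Therefore
$$
\rho(C)=q-i-1-\ell\ge q-n-\left\lfloor\frac{n-i-1}{k}\right\rfloor>r .
$$
Thus $Z$ is contained in a countable union of proper Zariski closed sets. It remains to prove that $Z$ is constructible.

Fix $J$. Consider the algebraic parameter space of triples $(s,x,L)$, where $x\in X$ lies in $D_j$ exactly when $j\notin J$, and $L\subseteq\C^J_0$ is a subspace of codimension at most $r$. To such a triple attach the ideal $\mathfrak a$ of the analytic local ring $(\mathscr O,\mathfrak m)$ of $X$ at $x$ generated, in a local trivialization of $\Acal$, by
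$$
s_j\quad(j\notin J)\qquad\text{and}\qquad\sum_{j\in J}a_j\log\frac{s_j}{s_j(x)}\quad(a\in L).
$$
The germ defined by $\mathfrak a$ has positive dimension if and only if $\dim_\C\mathscr O/(\mathfrak a+\mathfrak m^N)\ge N$ for every $N\ge 1$. The jets of the generators depend algebraically on $(s,x,a)$. Hence each of these inequalities is a Zariski closed rank condition, and the triples with a positive-dimensional germ form a Zariski closed set. Its projection $Z_J$ to the space of sections is constructible.

If $s\in Z_J$, the germ contains a non-constant holomorphic disc through $x$, and Lemma \ref{LemmaCurve} shows that $s\in Z$. Conversely, let $C$ be a curve with $\rho(C)\le r$, and let $J$ and $\Lambda$ be attached to $C$ as above. A general point of $C$ and the subspace $L=\Lambda\otimes\C$ show that $s\in Z_J$. Thus $Z=\bigcup_JZ_J$ is constructible.
\end{proof}

\section{Applications}

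\subsection{Hyperplanes}

\begin{proof}[Proof of Theorem \ref{ThmHyperplanes}]
Apply Theorem \ref{ThmRank} with $X=\Pro^n$, $\Acal=\mathscr O(1)$, and $k=1$. For general hyperplanes it gives $\rho(X,s)\ge q-2n+1$. This is at least $2d$ when $q\ge2n+2d-1$, so (i) follows from Theorems \ref{ThmPicard} and \ref{ThmEmb}.

For (ii), after adding hyperplanes we may assume $q=2n+2d-2$. Let $C$ be the line joining the points $D_1\cap\dots\cap D_n$ and $D_{n+1}\cap\dots\cap D_{2n}$. By general position these points are distinct and $C$ lies in no $D_j$. The line $C$ meets $\bigcup_jD_j$ in at most $2+(q-2n)=2d$ points. Choose a rational function $\varphi$ of degree $d$ on $C$ having all these points among its zeros and poles. Let $B$ be a connected component of the smooth curve
$$
\{(z,x)\in\C\times C:\varphi(x)=e^z\}.
$$
The two projections define a non-constant algebroid map to $U$ of degree at most $d$.
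\end{proof}

\subsection{Hypersurface sections}

\begin{proof}[Proof of Theorem \ref{ThmHypersurfaces}]
Let $\Acal=\mathscr O_X(k)$. Forms of degree $k$ on $\Pro^N$ take arbitrary values at any $k+1$ distinct points, as one sees using products of linear forms. This is the only property of the space of sections used in the proof of Theorem \ref{ThmRank}, so that proof applies to tuples of such forms. For general hypersurfaces we obtain
$$
\rho(X,s)\ge q-n-\left\lfloor\frac{n-1}{k}\right\rfloor\ge2d,
$$
and Theorems \ref{ThmPicard} and \ref{ThmEmb} apply.
\end{proof}

\end{document}
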